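\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gB}{g_{\mathrm B}}
\newcommand{\gS}{g_{\mathrm S}}

\title{\textbf{Expanding Ricci solitons of infinitely many topological types with the same asymptotic cone}}
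\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study gradient expanding Ricci solitons asymptotic to a fixed smooth cone. In every dimension $n\geq 7$ we find cones admitting such solitons, of positive scalar curvature, with every sufficiently large second Betti number. Thus the Ricci flows coming out of a single conical singularity can realise infinitely many homotopy types. The solitons are obtained by resolving an edge singularity with a Ricci-flat metric of B\"ohm and a periodic array of small Schwarzschild black holes.
\end{abstract}

\tableofcontents

\section{Introduction}

Ricci solitons were singled out by Hamilton \cite{Ham} as the self-similar solutions of the Ricci flow. An \emph{expanding soliton} is a complete Riemannian manifold $(M,g)$ with a vector field $V$ such that
\begin{equation}
\label{soliton}
2\Ric(g)+g=\Lie_Vg,
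\end{equation}
and it is called \emph{gradient} if $V$ is a gradient. Let $\gamma$ be a cone metric with smooth closed link and radial coordinate $r$. We say that the soliton is \emph{asymptotic} to $\gamma$ if the complement of a compact subset of $M$ can be identified with the end of the cone so that
\[
g=\gamma+O(r^{-2}),\qquad V=\tfrac12r\partial_r+O(r^{-1}),\qquad |\Rm|=O(r^{-2}).
\]
The self-similar flow defined by the soliton then has the cone as its initial value. For this reason expanding solitons are the proposed tool for continuing a Ricci flow past a conical singularity \cite{FIK,GS,BC}, and one would like to know how many of them a given cone can have.

There is uniqueness among solitons of positive curvature operator, by Deruelle \cite{Der}, and among K\"ahler solitons, by Conlon, Deruelle and Sun \cite{CDS}. In dimension four, Bamler and Chen \cite{BC} proved that the asymptotic cone depends properly on the soliton, for non-negative scalar curvature and a fixed underlying orbifold satisfying certain topological conditions. In general uniqueness fails. Angenent and Knopf \cite{AK} showed that the Ricci-flat cone over $S^p\times S^q$, with $p,q\geq2$ and $p+q\leq 8$, has infinitely many expanding solitons. These live on the two manifolds $\R^{p+1}\times S^q$ and $S^p\times\R^{q+1}$. Further instances of non-uniqueness were found recently in \cite{BCC,DOS,Neck}. These results leave open whether the \emph{topology} of a soliton is determined by its cone up to finitely many possibilities. As far as we know, every cone studied so far has come with only finitely many topological types.

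We show that there is no such finiteness in any dimension $n\geq7$. Our cones have positive scalar curvature and link $S^2\times S^3/\Z_k\times T^{n-6}$, where $k$ is large and fixed. Each of them is the asymptotic cone of gradient expanding solitons of positive scalar curvature with every sufficiently large second Betti number (Theorem~\ref{main}).

We start from a singular soliton with an edge along the torus. Transversally to the edge it is modelled on the Ricci-flat cone over $S^2\times S^3/\Z_k$. We resolve the edge with a small copy of B\"ohm's metric \cite{B1,B2}. This metric oscillates about its cone, and as in \cite{B1,AK} the oscillation selects a sequence of admissible scales $\eps\to0$. The Hopf circles are short compared with $\eps$, so we can collapse them inside small Riemannian Schwarzschild metrics. Along the edge there is room for about $1/\eps$ of these, and each contributes a class in second homology. We then perturb to an exact soliton without changing the cone.

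The smooth solitons underlying our singular one are those of Nienhaus and Wink \cite{NW}. Filling a short circle with a black hole metric is the idea of Anderson's Dehn filling \cite{And}. Periodic arrays of black holes go back to Myers \cite{My} and Korotkin and Nicolai \cite{KN}, and they appear in Ozuch's positive Einstein four-manifolds with large second Betti number \cite{Oz}.

\section{Symmetry and singular solitons}
\label{singular}

Throughout, $n\geq7$ and $j\coloneqq n-6$. We write $\Delta=\tr\nabla^2$, $\delta=-\Div$ and $\beta=\delta+\frac12d\tr$. The action $\mathring R$ of the curvature on symmetric two-tensors is normalised by $\mathring Rg=\Ric$, and $\Delta_L=\nabla^*\nabla+\dotsb$ is the Lichnerowicz Laplacian. For a metric $g$ and a vector field $X$ put
\[
\Err(g,X)\coloneqq2\Ric(g)+g-\Lie_Xg,\qquad Lh\coloneqq\Delta_Lh+h-\Lie_Xh.
\]
The linearisation of $\Err$ in $g$ is $h\mapsto Lh-\Lie_{(\beta h)^\sharp}g$. On a gradient soliton $L=\nabla^*\nabla-\nabla_X-2\mathring R$. On a Ricci-flat manifold we write $P\coloneqq\nabla^*\nabla-2\mathring R$.

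Two standard facts will be used repeatedly. First, $\tr P=-\Delta\tr$ and $\beta P=\nabla^*\nabla\beta$. By the maximum principle, a solution of $Ph=0$ that decays with its first derivative is therefore trace-free and divergence-free, and so solves the linearised Ricci-flat equation. Second, a solution of $Lh=0$ or $Ph=0$ defined off a submanifold of codimension $q$ extends smoothly if it is $O(\mathrm{dist}^{-a})$ with $a<q-2$.

Let $Y=S^2\times S^3$, with the metric
\[
g_Y=g_1+g_2,\qquad g_1=\tfrac14g_{S^2},\qquad g_2=\tfrac12g_{S^3}.
\]
Then $\Ric(g_Y)=4g_Y$, so the cone $g_C=dr^2+r^2g_Y$ is Ricci-flat. Let $\sigma$ be the unit Hopf one-form of $S^3\subset\mathbb C^2$, and let $Y_k=S^2\times S^3/\Z_k$, where $\Z_k$ acts by scalars. We identify tensors on $Y_k$ with their lifts to $Y$. Let $T=S^1\times T'$ be a flat cubic $j$-torus, with coordinate $x\in\R/D\Z$ on the first factor.

Denote by $G_N$ the group generated by
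\begin{itemize}
\item $\mathrm O(3)$ acting on $S^2$,
\item $\mathrm U(2)$ and complex conjugation acting on $S^3$,
\item the maps $x\mapsto-x$ and $x\mapsto x+D/N$, and the isometries of $T'$.
\end{itemize}
A tensor is \emph{invariant} if it is preserved by $G_N$. On blow-up limits, where $T$ becomes $\R^j$, we use the same word, requiring in the $x$-direction only the reflection.

An invariant symmetric two-tensor on $(0,\infty)\times Y\times T$ that is independent of $x$ is called \emph{radial}. It is a combination, with coefficients depending on $r$, of
\begin{equation}
\label{basis}
g_C,\quad dr^2-\tfrac15r^2g_Y,\quad dx^2,\quad g_{T'},\quad r^2\tau,\quad r^2\tau',
\end{equation}
where $\tau\coloneqq\frac15(6g_1-4g_2)$ and $\tau'\coloneqq g_2-\frac32\sigma^2$. The tensors $\tau$ and $\tau'$ are trace-free and divergence-free on $Y$, and $\Delta_L-8$ acts on them by $-8$ and $16$ respectively.

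From now on a dot denotes $r\,d/dr$. For the metric $g_C+g_T$ the operator $P$ is diagonal in the basis \eqref{basis}, and acts on the coefficients by
\begin{equation}
\label{euler}
v\longmapsto-r^{-2}(\ddot v+4\dot v-\mu v),\qquad\mu=0,\ 12,\ 0,\ 0,\ -8,\ 16.
\end{equation}
For the first four tensors only the Einstein constant of $Y$ enters, so the computation is the one on $\R^6\times T$.

We now look for a soliton of the form
\[
g_0=B\,dr^2+r^2g_Y+f^2g_T,\qquad X_0=\nabla u,
\]
with $B,f,u$ functions of $r$. Put
\[
\zeta\coloneqq\frac{\dot B}{2B},\qquad m\coloneqq\frac{\dot f}{f},\qquad E\coloneqq\frac{(r^2+8)B}2,\qquad m_*\coloneqq\frac{r^2}{r^2+8}.
\]
The warped product formulas turn \eqref{soliton} into
\begin{equation}
\label{ode}
\dot\zeta=4(B-1)-jm^2-\zeta(E-2-\zeta),\qquad\dot m=E(m_*-m),\qquad\dot u=E+\zeta-4-jm.
\end{equation}
The same equations hold if $Y$ is replaced by the unit sphere $S^5$, and we call the resulting metric $\hat g_0$. Multiplied by $Br^2$, its sectional curvatures $K_{ab}$ on the coordinate planes are
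\begin{equation}
\label{curvatures}
\zeta,\qquad B-1,\qquad-m,\qquad-m^2,\qquad(1+\zeta)m-m^2-\dot m,
\end{equation}
for planes of type radial--sphere, sphere--sphere, sphere--torus, torus--torus and radial--torus. Let $\lambda_+$ be the largest eigenvalue of the matrix $(K_{ab})$, with $K_{aa}=0$. Then $\langle\mathring Rh,h\rangle\leq\lambda_+|h|^2$ for diagonal $h$.

Solitons of this form were constructed in \cite{NW}. We need some extra information about them, so we give a direct argument.

\begin{prop}
\label{background}
There is $c_0=c_0(n)>0$ such that for each $c\in(0,c_0)$ the system \eqref{ode} has a solution on $(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] $B,f,u$ are analytic in $r^2$ near $r=0$, with $B(0)=f(0)=1$. Thus $\hat g_0$ is smooth on $\R^6\times T$.
\item[(ii)] As $r\to\infty$ we have $B=c^{-2}+O(r^{-2})$, $f/r=f_\infty+O(r^{-2})$ with $f_\infty>0$, $X_0=\frac12r\partial_r+O(r^{-1})$ and $|\Rm|=O(r^{-2})$.
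\item[(iii)] The scalar curvature satisfies $R\geq2\lambda_+$ and $R\geq6(B-1)/(Br^2)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
In the variables $(r^2,B-1,\zeta,m)$ the system is autonomous. The origin is an equilibrium with diagonalisable linear part and eigenvalues $2,2,-4,-4$. Its unstable manifold contains, for each $\kappa>0$, a solution given by convergent power series in $r^2$ and $\kappa r^2$, beginning with
\[
B=1+\kappa r^2+\dotsb,\qquad\zeta=\kappa r^2+\dotsb,\qquad m=\tfrac1{12}r^2+\dotsb.
\]
This gives (i). Since $m_*$ is increasing, $0<m<m_*$ persists. Where $\zeta=1$ we have $\dot\zeta=-\frac12r^2B-1-jm^2<0$, so $\zeta<1$ persists too.

Fix $C_1>j$. We claim that for large $\kappa$
\begin{equation}
\label{large}
\zeta>0\quad\text{and}\quad B-1\geq C_1m_*\quad\text{for all }r>0.
\end{equation}
As $\kappa\to\infty$, the solution converges on bounded intervals of the variable $\kappa r^2$ to a solution of
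\[
m=0,\qquad\dot\zeta=4(B-1)-\zeta(4B-2-\zeta).
\]
For this limit $\zeta>0$. Moreover $B\to\infty$, since if $B$ were bounded the equation would keep $\zeta$ away from zero at infinity. Hence, for large $\kappa$, the claim holds up to a point where $B>1+C_1$. Beyond that point $\dot\zeta\geq4C_1-j>0$ at any first zero of $\zeta$, which is impossible. So the solution exists for all $r$ and satisfies \eqref{large}.

Now $\dot\zeta\leq4B-\frac12r^2B\zeta$, so the dot derivative of $r^2\zeta$ is at most $r^2B(6-\frac12r^2\zeta)$. It follows that $r^2\zeta\leq12$. Therefore $B=B_\infty+O(r^{-2})$, and $B_\infty$ is continuous in $\kappa$. Since $B_\infty\to\infty$ with $\kappa$, every large value $c^{-2}$ is attained.

The function $q\coloneqq\dot m/m_*$ is positive, starts at $4/3$ and satisfies
\[
\dot q=(4m_*+2\zeta-2)q+E\bigl(2(1-m_*)-q\bigr)\leq E\bigl(2-\tfrac12q\bigr),
\]
because $4m_*\leq E/2$. So $0\leq\dot m\leq4m_*$. In particular $m=1+O(r^{-2})$, and (ii) follows from \eqref{ode} and \eqref{curvatures}.

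Finally put $K_0=(B-1)/(Br^2)$. By \eqref{large}, all curvatures involving a torus direction are at most $7K_0/C_1$ in absolute value, and the others are positive. If we discard the former, $\lambda_+$ is at most the largest row sum of $(K_{ab})$. Then $R-2\lambda_+\geq12K_0$, because at least twelve sphere--sphere entries lie outside any given row and the corresponding column. Taking $C_1$ large in terms of $n$ gives (iii).
\end{proof}

Fix such a solution. By (ii) and Shi's estimates for the associated flow, all derivatives of the curvature are bounded on $\{r\geq1\}$. Near $r=0$ we have $g_0=g_C+g_T+O(r^2)$, so $g_0$ has an edge along $T$. The same substitution that gives \eqref{euler} shows that, for $g_0$, the operator $L$ acts on the coefficients of $r^2\tau$ and $r^2\tau'$ by
\begin{equation}
\label{tt}
v\longmapsto-\frac1{Br^2}(\ddot v+E\dot v-\mu Bv),\qquad\mu=-8,\ 16.
\end{equation}

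For every $a>0$ the function $r^{-a}$ is a strict supersolution at infinity. By exhaustion and the maximum principle, the solutions for $\mu=-8$ that are $O(r^{-4})$ at infinity form a line, and they decay faster than any power. Let $w$ be a generator. The exponents at $r=0$ are $-2\pm2i$, so
\begin{equation}
\label{wexp}
w=\re(A'r^{-2+2i})+O(1)\quad\text{as }r\to0,\qquad A'\in\mathbb C\setminus\{0\}.
\end{equation}

\begin{prop}
\label{outer}
Let $h$ be a radial solution of $Lh=0$ for $g_0$, with $|h|\leq Cr^{-2}(1+r)^{-4}$. Then $h$ is a constant multiple of $wr^2\tau$.
\end{prop}

\begin{proof}
The operator $L$ preserves the span of the first four tensors in \eqref{basis}, and the span of each of the last two. The coefficient of $r^2\tau$ is a multiple of $w$ by definition. For $r^2\tau'$ the exponents at $r=0$ are $-2\pm\sqrt{20}$. Its coefficient therefore tends to zero at both ends, and vanishes by the maximum principle for \eqref{tt}.

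The remaining part of $h$ can be regarded as a diagonal solution for $\hat g_0$. Its singularity along $\{0\}\times T$ has codimension six and is removable. Put $\mathcal A=-\Delta-X_0-2\lambda_+$, so that $\mathcal A|h|\leq0$ weakly. Tracing \eqref{soliton} gives $\Delta u=R+n/2$, whence
\[
\mathcal Ae^{-u}=(R+\tfrac n2-2\lambda_+)e^{-u}>0.
\]
Adding a small multiple of $(1+r^2)^{-1}$ to $e^{-u}$ gives a positive strict supersolution which decays more slowly than $|h|$. By the maximum principle, this part of $h$ vanishes.
\end{proof}

\section{Ricci-flat models and their deformations}
\label{models}

B\"ohm \cite{B1,B2} proved that $\R^3\times S^3$ carries a complete Ricci-flat metric
\[
\gB=dt^2+a(t)^2g_{S^2}+b(t)^2g_{S^3},\qquad a(0)=0,\quad b(0)=1,
\]
with $a'\to1/2$ and $b'\to1/\sqrt2$ as $t\to\infty$. Define $r$ and $y$ by
\[
a=\tfrac12re^{3y/5},\qquad b=\tfrac1{\sqrt2}re^{-2y/5}.
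\]
Then $(y,\dot y)\to0$ at infinity, and the Ricci-flat equations give
\begin{align*}
(r')^2\bigl(20-\tfrac65\dot y^2\bigr)&=8e^{-6y/5}+12e^{4y/5},\\
\ddot y+4\dot y-\tfrac6{25}\dot y^3&=4(r')^{-2}\bigl(e^{-6y/5}-e^{4y/5}\bigr).
\end{align*}
Thus $r'=1+O(y^2+\dot y^2)$ and $\ddot y+4\dot y+8y=O(y^2+\dot y^2)$. This is a planar focus with eigenvalues $-2\pm2i$, and $y\not\equiv0$. Hence there is $A\in\mathbb C\setminus\{0\}$ such that, with all derivatives,
\begin{equation}
\label{bohm}
y=\re(Ar^{-2+2i})+O(r^{-4}),\qquad\gB=g_C+\re(Ar^{-2+2i})\,r^2\tau+O(r^{-4}).
\end{equation}
Fix $p_0>0$ with $(2\pi/p_0)^2>2\sup|\mathring R_{\gB}|$.

\begin{lemma}
\label{bohmlemma}
Let $h$ be an invariant solution of $Ph=0$ on $(\R^3\times S^3,\gB)\times\R^j$. Suppose that $h$ has period $p\leq p_0$ in $x$ and that $h=O(r^{-2})$. Then $h$ is radial, and there is $c_1\in\R$ such that the coefficient of $r^2\tau$ in $h$ is
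\[
\re\bigl(c_1(1-i)Ar^{-2+2i}\bigr)+o(r^{-2}).
\]
If $c_1=0$, then $h=0$.
\end{lemma}

\begin{proof}
By the choice of $p_0$, the non-constant Fourier modes in $x$ vanish by the maximum principle. The coefficients of $dx^2$ and $g_{T'}$ are decaying harmonic functions, so they vanish as well. The coefficient $v$ of $b^2\tau'$ satisfies $\Delta v=8v/b^2$ and is also zero. So $h$ is an $\mathrm O(3)\times\mathrm O(4)$-invariant, trace-free solution of the linearised Ricci-flat equation on $\R^3\times S^3$.

Choose $c_1$ and a smooth vector field $\xi=\xi(t)\partial_t$ so that $h-c_1\gB-\Lie_\xi\gB$ has no $dt^2$ term and its $S^3$-component vanishes at $t=0$. This tensor is given by variations $\hat a,\hat b$ of $\log a,\log b$. Both vanish at $t=0$, the first by smoothness. With $H=2a'/a+3b'/b$ they satisfy
\begin{align*}
\hat a''+H\hat a'+(2\hat a'+3\hat b')a'/a&=-2\hat a/a^2,\\
\hat b''+H\hat b'+(2\hat a'+3\hat b')b'/b&=-4\hat b/b^2.
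\end{align*}
This system is regular singular at $t=0$ with exponents $0,-1,-1,-2$, so $\hat a=\hat b=0$. Thus $h=c_1\gB+\Lie_\xi\gB$.

The $dt^2$ component gives $\xi(t)=-\frac12c_1t+O(1)$. Half the difference of the eigenvalues of $h$ along $S^2$ and $S^3$ equals $\xi(y)$, and it differs from the coefficient of $r^2\tau$ by $O(r^{-4})$. The expansion now follows from \eqref{bohm}. If $c_1=0$, then $\Div\xi=\frac12\tr h=0$, so $\xi=0$.
\end{proof}

The second model is the five-dimensional Riemannian Schwarzschild metric on $\R^2\times S^3$,
\[
\gS=U\,d\theta^2+U^{-1}ds^2+s^2g_{S^3},\qquad U(s)=1-s^{-2},
\]
where $s\geq1$ and $\theta\in\R/2\pi\Z$. We let $\mathrm O(2)$ act on $\R^2$, and $\mathrm O(3)\times\mathrm O(1)$ on $S^3\subset\R^3\times\R$. The next result is a case of the absence of static perturbations of this black hole (cf.\ \cite{RW,KI}). We include a proof for the decay rate that we need.

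\begin{lemma}
\label{schwarzschild}
If $h$ is an $\mathrm O(2)\times\mathrm O(3)\times\mathrm O(1)$-invariant solution of $Ph=0$ for $\gS$ with $h=O(s^{-3/2})$, then $h=0$.
\end{lemma}

\begin{proof}
By elliptic estimates $\nabla^ih=O(s^{-3/2-i})$. So $h$ is trace-free, divergence-free and solves the linearised Ricci-flat equation. Every $\mathrm O(3)$-invariant one-form on $S^3$ is a differential, and every such trace-free tensor is a trace-free Hessian. We may therefore assume that $h$ is built from one zonal harmonic $\Theta$, with eigenvalue $\lambda=l(l+2)$. The reflection forces $l$ to be even.

Suppose that $l\geq2$. Write the mixed part of $h$ as $\alpha\otimes d\Theta+d\Theta\otimes\alpha$, with $\alpha$ a one-form on $\R^2$. Write its trace-free spherical part as $2s^2\eta\,\nabla^2_0\Theta$. The smooth vector field
\[
\xi=\Theta\,(\alpha-s^2d\eta)^\sharp+\eta\,\nabla^{S^3}\Theta
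\]
is $O(s^{-1/2})$, and
\begin{equation}
\label{rw}
h-\Lie_\xi\gS=2\Theta\bigl(H_0U\,d\theta^2+H_1U^{-1}ds^2+H_2s^2g_{S^3}\bigr),
\end{equation}
where the $H_i$ are smooth on $[1,\infty)$ and $O(s^{-3/2})$. Linearise the trace-free spherical part of the Ricci-flat equation, and the Codazzi and Gauss equations of the level sets of $s$. We get, in this order,
\begin{gather*}
H_0+H_1+H_2=0,\\
H_0'+2H_2'+\frac{U'}{2U}(H_0-H_1)=\frac{H_0+2H_1}s,\\
\lambda H_0+2(\lambda-3)H_2=-6H_1+3sUH_0'+3(2s-s^{-1})H_2'.
\end{gather*}
In terms of $z=2s^2-1$ and $\Phi=2H_0+4H_2$, the last two equations read
\begin{equation}
\label{first}
(z^2-1)\Phi_z+\tfrac12z\Phi=-3H_0,\qquad(\lambda-6)\Phi=6z\Phi_z-12(H_0)_z.
\end{equation}
Eliminating $H_0$, we find that $\Psi=(z^2-1)\Phi$ satisfies
\[
\Psi_{zz}=\frac{\lambda}{4(z^2-1)}\Psi,\qquad\Psi(1)=0.
\]
If $\Psi\not\equiv0$, then $|\Psi|$ is convex and increasing. The exponents at infinity are $1+l/2$ and $-l/2$, so $|\Psi|$ grows at least like $z^2$. This contradicts $\Phi\to0$. Hence $\Phi=0$, and all the $H_i$ vanish by \eqref{first}. Now $h=\Lie_\xi\gS$, and $\beta h=0$ gives $\nabla^*\nabla\xi=0$. Since $\xi$ decays, it is zero.

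If $l=0$, then $h$ itself has the form on the right of \eqref{rw} with $\Theta=1$, and $H_0(1)=H_1(1)$ by smoothness. On $\{s>1\}$, subtracting the Lie derivative along $sH_2\partial_s$ removes the spherical part. By the linearised Birkhoff theorem, what remains is a change of mass and a rescaling of $\theta$. The latter is excluded by the decay. So for some constant $\nu$
\[
H_0+H_1=(sH_2)',\qquad H_0-H_1=\frac{2H_2-\nu}{s^2U}-(sH_2)'.
\]
Letting $s\to1$ in the second equation gives first $\nu=2H_2(1)$ and then $H_2(1)=0$. The first equation and $\tr h=0$ give $sH_2'+4H_2=0$. Thus $H_2=0$, $\nu=0$ and $h=0$.
\end{proof}

\section{Approximate solutions}
\label{approximate}

We keep $g_0$ and $T$ fixed, and let $k$ and $N$ be large integers. Constants are independent of $k$ and $N$ unless we say otherwise.

Scale $w$ so that $|A'|=|A|$, and call $\eps>0$ \emph{admissible} if
\begin{equation}
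\label{phase}
A\eps^{-2i}=A'.
\end{equation}
The admissible numbers form a geometric sequence with ratio $e^\pi$. So for each $N$ there is exactly one admissible $\eps$ with
\[
p\coloneqq\frac D{N\eps}\in(e^{-\pi}p_0,p_0].
\]
We always use this $\eps$. It is comparable to $1/N$.

We first resolve the edge. On $\R^3\times S^3/\Z_k\times T$ consider the metric $\eps^2\gB+g_T$, and multiply the coordinates $r$ and $t$ of Section~\ref{models} by $\eps$. By \eqref{wexp}, \eqref{bohm} and \eqref{phase}, for $\eps\ll r\leq1$ this metric differs from
\[
g_0+\eps^2wr^2\tau
\]
by $O(r^2+\eps^4r^{-4})$. We use the first metric for $r\leq\eps^{2/3}$ and the second for $r\geq2\eps^{2/3}$, interpolating with a standard cut-off function of $r$. With the same cut-off we let $X$ be $0$ in the inner region and $X_0$ in the outer one. We extend $t$ as the distance from the singular orbit $\{t=0\}$.

Next we insert the black holes. Their \emph{centres} are the $N$ submanifolds $\{t=0,\ x\in(D/N)\Z\}$, which are spaced $p\eps$ apart. Let $s=(t^2+\bar x^2)^{1/2}$, where $\bar x$ is the distance from $x$ to $(D/N)\Z$. Near a centre $s$ is the radial coordinate of $\R^3\times\R$, and the metric is
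\[
ds^2+s^2g_{S^3}+\eps^2\sigma^2+\eps^2g_{\CP^1}+g_{T'}+O(s^2/\eps^2).
\]
The Hopf circles have length $2\pi\ell$, where $\ell\coloneqq\eps/k$. Remove the set $\{s<\ell\}$ and collapse these circles along $\{s=\ell\}$. The metric
\begin{equation}
\label{hole}
U(s/\ell)^{-1}ds^2+s^2g_{S^3}+U(s/\ell)\,\eps^2\sigma^2+\eps^2g_{\CP^1}+g_{T'}
\end{equation}
is smooth on the resulting space. Apart from the factor $T'$, it is a Riemannian submersion over $\CP^1$ with totally geodesic fibres $\ell^2\gS$. We use it for $s\leq\eps k^{-1/2}$, and pass back to the previous metric on $\eps k^{-1/2}\leq s\leq2\eps k^{-1/2}$ by a cut-off function of $s$.

This defines a complete manifold $(M_N,g)$ and a vector field $X$ on it, both invariant under $G_N$.

\begin{lemma}
\label{topology}
We have $b_2(M_N)=N+j(j-1)/2$. The space $H^1(M_N;\R)$ contains no non-zero invariant class.
\end{lemma}

\begin{proof}
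Write $M_N=M'\times T'$. Let $\Omega$ be the complement of $N$ disjoint balls in $\R^3\times S^1$, and let $D_k$ be the disc bundle over $\CP^1$ with boundary $S^3/\Z_k$. Then $M'$ is the union of $\Omega\times S^3/\Z_k$ and $N$ copies of $S^3\times D_k$, glued along copies of $S^3\times S^3/\Z_k$.

With real coefficients, the overlaps have no homology in degrees one and two. The first piece has $b_1=1$ and $b_2=0$, and each of the others has $b_1=0$ and $b_2=1$. By Mayer--Vietoris, $b_2(M')=N$ and $H_1(M';\R)$ is spanned by the $x$-circle. The K\"unneth formula gives $b_2(M_N)$, and the element of $G_N$ acting by $-1$ on $T$ acts by $-1$ on $H^1(M_N;\R)$.
\end{proof}

Put $\rho\coloneqq\min(s,1)$. For $\eps\ll r\leq1$ it is comparable to $r$. By construction $|\nabla^i\Rm|\leq C_i\rho^{-2-i}$. Fix $\alpha\in(0,1)$. We define local H\"older norms $|\cdot|_{i,\alpha}$ at a point by pulling back, with the exponential map, to a ball whose radius is a small fixed multiple of $\rho$, and measuring derivatives at the scale $\rho$. In this way the short circles have no effect on the Schauder constants. Define weights
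\[
W_0\coloneqq\begin{cases}(\eps/\rho)^{3/2}&\text{if }\rho\leq\eps,\\(\eps/\rho)^2(1+r)^{-4}&\text{if }\rho>\eps,\end{cases}
\qquad W_1\coloneqq\rho^{-2}\min(1,\eps/\rho)\,W_0,
\]
and norms on invariant symmetric two-tensors
\[
\|h\|_0\coloneqq\sup W_0^{-1}|h|_{2,\alpha},\qquad\|F\|_1\coloneqq\sup W_1^{-1}|F|_{0,\alpha}.
\]

\begin{prop}
\label{error}
We have $\|\Err(g,X)\|_1\leq C(k^{-7/4}+\eps^{1/3})$.
\end{prop}

\begin{proof}
All the estimates below hold also for derivatives at the scale $\rho$.

The fibres of \eqref{hole} are Ricci-flat and the curvature form $d\sigma$ is parallel on $\CP^1$. By O'Neill's formulas the Ricci tensor of \eqref{hole} is $O(\eps^{-2})$. Where $s$ is comparable to $\eps k^{-1/2}$, the two metrics being glued differ by $O(\ell^2/s^2+s^2/\eps^2)=O(1/k)$, which again contributes $O(\eps^{-2})$. So on $\{s\leq2\eps k^{-1/2}\}$
\[
W_1^{-1}|\Err|\leq C(s/\eps)^{7/2}\leq Ck^{-7/4}.
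\]

On the rest of $\{r\leq2\eps^{2/3}\}$ we have $\Err=O(1)$. Indeed $\eps^2\gB+g_T$ is Ricci-flat, $X=O(r)$, and on the gluing annulus the two metrics differ by $O(r^2)$. Here $W_1^{-1}\leq C\eps^{1/3}$.

On $\{r\geq2\eps^{2/3}\}$ the tensor $wr^2\tau$ is trace-free, divergence-free and in the kernel of $L$. So $\Err$ is quadratic in it, and the quadratic terms come from the Ricci tensor alone. They are $O(\eps^4r^{-6})$ for $r\leq1$ and $O(\eps^4r^{-4})$ for $r\geq1$. Hence $W_1^{-1}|\Err|\leq C\eps/\rho\leq C\eps^{1/3}$.
\end{proof}

\section{The linearised equation}
\label{linear}

From now on $L$ is the operator associated with $(g,X)$. Its first-order coefficient is unbounded at infinity, so we use the Schauder theory of Lunardi \cite{Lun}, in the form developed for manifolds in \cite[Section~2]{Der} and \cite[Section~5.2]{BC}. On a manifold of bounded geometry, let $\mathcal A=\nabla^*\nabla-\nabla_X+(\text{lower order terms})$. Suppose that the lower order coefficients and $\nabla X$ are bounded with all their derivatives. Then bounded solutions satisfy
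\[
\|h\|_{C^{2,\alpha}}\leq C(\|h\|_{C^0}+\|\mathcal Ah\|_{C^{0,\alpha}}).
\]
Moreover, for large $\lambda$, the equation $(\mathcal A+\lambda)h=F$ has a unique bounded solution for each $F\in C^{0,\alpha}$.

Conjugation by $(1+r^2)^2$ preserves this class of operators. Applying the estimate at infinity, and the usual interior estimates elsewhere, we get
\begin{equation}
\label{schauder}
\|h\|_0\leq C\bigl(\sup W_0^{-1}|h|+\|Lh\|_1\bigr).
\end{equation}
At infinity $L=\nabla^*\nabla-\nabla_X+O(r^{-2})$, and $(-\Delta-X)r^{-a}=(a/2+o(1))r^{-a}$. Using $r^{-4}$ as a barrier, plus a multiple of $r^{-2}$ which we let tend to zero, we find a fixed $r_0$ such that
\begin{equation}
\label{barrier}
\sup_{r\geq r_0}W_0^{-1}|h|\leq C\Bigl(\sup_{r=r_0}W_0^{-1}|h|+\|Lh\|_1\Bigr)
\end{equation}
whenever $\|h\|_0<\infty$.

\begin{prop}
\label{inverse}
There is a constant $C$ with the following property. For all sufficiently large $k$ and $N$, and every invariant $F$ with $\|F\|_1<\infty$, there is a unique invariant $h$ with $Lh=F$ and $\|h\|_0<\infty$. It satisfies $\|h\|_0\leq C\|F\|_1$.
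\end{prop}

\begin{proof}
For fixed $k$ and $N$, the analogues of \eqref{schauder} and \eqref{barrier} hold for $L+\lambda$ with $\lambda\geq0$. So these operators are semi-Fredholm on the space of invariant $h$ with $\|h\|_0+\|Lh\|_1<\infty$. They are invertible for large $\lambda$, so $L$ has index zero. It therefore suffices to prove the estimate $\|h\|_0\leq C\|Lh\|_1$.

Suppose that it fails. By \eqref{schauder} there is a sequence with $k,N\to\infty$ along which
\[
\sup W_0^{-1}|h|=1,\qquad\|h\|_0\leq C,\qquad\|Lh\|_1\to0.
\]
We pass to subsequences without further comment, and assume that $p$ converges.

\smallskip
\emph{The two limits.} Away from the centres, $\eps^{-2}g$ lifts to $S^3$ and converges to the product of $\gB$ with $\R^j$. The tensors $\eps^{-2}h$ converge to an invariant periodic solution $h_1$ of $Ph_1=0$. It is $O(r^{-2})$ at infinity and $O(s^{-3/2})$ near the centres. These have codimension four, so $h_1$ extends smoothly. Let $c_1$ be the constant given by Lemma~\ref{bohmlemma}.

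On compact subsets of $\{r>0\}$ the metric $g$ itself converges to $g_0$, and $\eps^{-2}h$ converges to a solution $h_2$ of $Lh_2=0$. This solution is radial, because the period in $x$ tends to zero. By Proposition~\ref{outer}, $h_2=c_2wr^2\tau$ for some $c_2\in\R$.

\smallskip
\emph{The neck.} Consider the region $r_1\eps\leq r\leq1$, with $r_1$ a large fixed number. There $W_0$ is comparable to $\eps^2r^{-2}$, and $g$ and $X$ are independent of $x$. Let $\bar h$ be the average of $h$ over all translations in $x$. Since the period of $h$ is $p\eps$,
\begin{equation}
\label{average}
|h-\bar h|\leq C(\eps/r)W_0.
\end{equation}
Also $L\bar h$ is the average of $Lh$, $g=g_C+g_T+O(\eps^2r^{-2}+r^2)$, and $X=O(r)$. Let $v$ be any coefficient of $\bar h$ in the basis \eqref{basis}. By \eqref{euler}, the bounded function $\hat v=(r/\eps)^2v$ satisfies
\[
\ddot{\hat v}-(4+\mu)\hat v=O(\eps/r+r).
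\]
If $\mu\geq0$, a large multiple of $\eps/r+r$ is a barrier, and
\begin{equation}
\label{stable}
\hat v=O(\eps/r+r).
\end{equation}
For the coefficient of $r^2\tau$ we have $4+\mu=-4$. Variation of constants, starting from $r=\eps^{1/2}$, gives bounded complex numbers $\Lambda_\eps$ with
\begin{equation}
\label{oscillating}
\hat v=\re(\Lambda_\eps r^{2i})+O(\eps/r+r).
\end{equation}
Let $\Lambda$ be their limit. Comparing \eqref{oscillating} with $h_2$ as $r\to0$, and using \eqref{wexp}, we get $\Lambda=c_2A'$. Now compare it with $h_1$ as $r/\eps\to\infty$. By \eqref{phase} we have $r^{2i}=(A/A')(r/\eps)^{2i}$, so Lemma~\ref{bohmlemma} gives $\Lambda=c_1(1-i)A'$. Thus
\[
c_2=c_1(1-i).
\]
Since $c_1$ and $c_2$ are real, both vanish. So $h_1=0$, $h_2=0$ and $\Lambda=0$. Together with \eqref{average}, \eqref{stable}, \eqref{oscillating} and \eqref{barrier}, this shows that $W_0^{-1}|h|\to0$ uniformly on $\{\rho\geq\eta\eps\}$, for every $\eta>0$.

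\smallskip
\emph{The black holes.} There are therefore points with $W_0^{-1}|h|\geq1/2$ and $\rho/\eps\to0$. Near a centre, the stabiliser of a point in $\mathrm U(2)$ rotates the directions of $\CP^1$. So $h$ is the sum of a tensor on the fibre and multiples of $g_{\CP^1}$ and $g_{T'}$, all depending only on the position in the fibre. Rescale so that $\rho=1$ at the chosen points, and divide $h$ by the value of $W_0$ there. We obtain in the limit a non-zero solution of $Ph=0$ which is $O(s^{-3/2})$.

If $\rho/\ell$ stays bounded, the limit space is, up to scale, the product of $\gS$ with $\R^{n-5}$. The coefficients along the flat factor are decaying harmonic functions, so they vanish. The part along $\gS$ has the symmetry required in Lemma~\ref{schwarzschild}, so it vanishes too.

If $\rho/\ell\to\infty$, we unwrap the Hopf circle, and the limit space is the flat $(\R^4\setminus\{0\})\times\R^{n-4}$. The components of the limit are harmonic functions on $\R^4\setminus\{0\}$ bounded by $Cs^{-3/2}$, and again they vanish. In both cases we have a contradiction.
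\end{proof}

\section{Construction of the solitons}
\label{construction}

We solve \eqref{soliton} in DeTurck gauge. For a small invariant tensor $h$ put
\[
\tilde g\coloneqq g+h,\qquad V\coloneqq X-\tilde g^{-1}(\beta_gh).
\]
The term containing $X$ in $\Err(\tilde g,V)$ is linear in the metric. Hence
\[
\Err(\tilde g,V)=\Err(g,X)+Lh+Q(h),
\]
where $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$ with coefficients depending smoothly on $h$. We have $W_0\leq k^{3/2}$ and $\rho^{-2}W_0^2\leq k^{3/2}W_1$. So, as long as $k^{3/2}(\|h\|_0+\|h'\|_0)$ is small,
\[
\|Q(h)-Q(h')\|_1\leq Ck^{3/2}(\|h\|_0+\|h'\|_0)\|h-h'\|_0.
\]

Put $e\coloneqq k^{-7/4}+\eps^{1/3}$. We can make $k^{3/2}e$ as small as we like, by taking first $k$ large and then $N$ large in terms of $k$. By Propositions~\ref{error} and~\ref{inverse}, the map
\[
h\longmapsto-L^{-1}\bigl(\Err(g,X)+Q(h)\bigr)
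\]
is then a contraction of a ball $\{\|h\|_0\leq Ce\}$. Its fixed point is smooth by elliptic regularity. We have proved the following.

\begin{prop}
\label{existence}
If $k$ is sufficiently large and $N$ is sufficiently large in terms of $k$, then $M_N$ carries an invariant expanding soliton $(\tilde g,V)$. On the end, $\tilde g-g_0$ and its first two derivatives are $O(r^{-4})$.
\end{prop}

Since $V-X_0=O(r^{-4})$, Proposition~\ref{background} shows that this soliton is asymptotic to
\begin{equation}
\label{cone}
c^{-2}dr^2+r^2(g_Y+f_\infty^2g_T)\quad\text{on }(0,\infty)\times Y_k\times T.
\end{equation}
This cone does not depend on $N$. It remains to establish two properties of the soliton. In the next two proofs all operators refer to $\tilde g$, and constants may depend on $k$ and $N$.

\begin{lemma}
\label{gradient}
The vector field $V$ is a gradient.
\end{lemma}

\begin{proof}
Put $\omega=dV^\flat$. The contracted Bianchi identity applied to \eqref{soliton} gives $\nabla^*\nabla V=\Ric(V)$. So the Hodge Laplacian of $V^\flat$ is
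\[
2\Ric(V,\cdot)=\iota_V\omega+d|V|^2-V^\flat.
\]
Applying $d$, we get
\begin{equation}
\label{omega}
\omega=-d\delta\omega+d\iota_V\omega.
\end{equation}

The principal orbits of the identity component of $G_N$ form a surface $\Sigma$, which we give the quotient metric. Let $J$ be the volume of the orbits. It tends to zero at the singular orbits. The stabiliser in $G_N$ of a point of a principal orbit fixes no non-zero vector tangent to the orbit, so invariant one-forms are pulled back from $\Sigma$. Thus $\omega=\phi\vol_\Sigma$, and \eqref{omega} becomes
\[
\Div_\Sigma\bigl(J^{-1}\nabla(J\phi)+\phi V\bigr)=\phi.
\]
For $\eta>0$ the function $\phi_\eta\coloneqq\max(\phi-\eta/J,0)$ vanishes near the singular orbits. Kato's inequality gives, in the sense of distributions,
\[
\Div_\Sigma\bigl(J^{-1}\nabla(J\phi_\eta)+\phi_\eta V\bigr)\geq\bigl(\phi-\eta\Div_\Sigma(V/J)\bigr)\mathbf 1_{\{\phi_\eta>0\}}.
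\]

Let $\chi$ be a standard cut-off function of $r$, equal to $1$ for $r\leq r_2$ and to $0$ for $r\geq2r_2$. The function $\Delta_\Sigma\chi-\langle\nabla\log J+V,\nabla\chi\rangle$ is bounded independently of $r_2$. Testing with $\chi$ therefore gives
\[
\int_{\{\phi_\eta>0\}}\chi\bigl(\phi-\eta\Div_\Sigma(V/J)\bigr)\leq C\int_{\{r_2\leq r\leq2r_2\}}|\phi|,
\]
with integrals taken over $\Sigma$. The function $J\Div_\Sigma(V/J)=2\Div_\Sigma V-\Div V$ is bounded on compact subsets of $M_N$, and $\eta/J<\phi$ on the domain of integration. By dominated convergence, the left-hand side tends to $\int\chi\max(\phi,0)$ as $\eta\to0$.

On the end $V^\flat=du+h(X,\cdot)-\beta_gh$, so $\phi=O(r^{-3})$. The annulus has area $O(r_2^2)$. Letting $r_2\to\infty$ gives $\phi\leq0$, and the same argument applies to $-\phi$. So $V^\flat$ is closed. Being invariant, it is exact by Lemma~\ref{topology}.
\end{proof}

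The second property is an instance of a general principle for conical expanders (cf.\ \cite{Chan}), which has a short proof here.

\begin{lemma}
\label{scalar}
The scalar curvature $R$ of $\tilde g$ is positive.
\end{lemma}

\begin{proof}
On any expanding soliton
\[
\Delta R+V(R)+R=-2|\Ric|^2\leq-\tfrac2nR^2,\qquad\Div V=R+\tfrac n2.
\]
By Propositions~\ref{background} and~\ref{existence}, $R>0$ outside a compact set. So $R_-\coloneqq\max(-R,0)$ has compact support, and evaluating the inequality at a minimum of $R$ gives $R_-\leq n/2$. Integrating the inequality over $\{R<0\}$, with Kato's inequality for the first term, yields
\[
\Bigl(1-\frac2n\Bigr)\int R_-\Bigl(R_--\frac n2\Bigr)\geq0.
\]
Thus $R_-$ takes only the values $0$ and $n/2$, and so it vanishes. The strong maximum principle now gives $R>0$.
\end{proof}

The link of \eqref{cone} has metric $c^2g_Y+c^2f_\infty^2g_T$. The side $D$ of the torus was arbitrary and does not affect $f_\infty$, so the second summand can be any flat cubic metric. The cone has positive scalar curvature by Proposition~\ref{background}(iii). We have arrived at our main result.

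\begin{theorem}
\label{main}
Let $n\geq7$, let $0<c<c_0(n)$, and let $(T,g_T)$ be a flat cubic torus of dimension $j=n-6$. For every sufficiently large $k$, the cone over
\[
\bigl(S^2\times S^3/\Z_k\times T,\ c^2g_Y+g_T\bigr)
\]
has positive scalar curvature and the following property. For every sufficiently large integer $N$, it is the asymptotic cone of a complete $n$-dimensional gradient expanding Ricci soliton $M_N$ of positive scalar curvature with
\[
b_2(M_N)=N+\tfrac12j(j-1).
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{existence}, with $D$ chosen so that \eqref{cone} is the given cone. The remaining statements are Lemmas~\ref{topology}, \ref{gradient} and~\ref{scalar}.
\end{proof}

\section{Ricci flows out of the cone}

Let $(M_N,\tilde g,V)$ be one of these solitons. Let $\varphi_t$ be the flow of $-V/t$ with $\varphi_1$ the identity, where $t$ now denotes time. Then $t\varphi_t^*\tilde g$ is a Ricci flow for $t>0$. Since the curvature decays quadratically, this flow converges as $t\to0$ to the asymptotic cone, in the pointed Gromov--Hausdorff sense and smoothly away from the vertex \cite{CD}. Theorem~\ref{main} therefore gives the following.

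\begin{corollary}
In every dimension $n\geq7$ there is a cone of positive scalar curvature, smooth away from its vertex, which is the initial value of infinitely many complete self-similar Ricci flows on pairwise non-homotopy-equivalent manifolds. Each of these flows has positive scalar curvature, and has bounded curvature at each positive time.
\end{corollary}

For $n=7$ the link is $S^2\times S^3/\Z_k\times S^1$. The flows live on the manifolds obtained from $\R^3\times S^1\times S^3/\Z_k$ by replacing $N$ copies of $D^4\times S^3/\Z_k$ with $S^3\times D_k$.

\begin{remark}
Fix $k$ and let $N\to\infty$. On compact subsets of $\{r>0\}$ the solitons converge to the singular soliton $g_0$, so they do not collapse. The maximum of their curvature is comparable to $\ell^{-2}$, hence to $N^2$. In these dimensions, then, the asymptotic cone bounds neither the topology nor the curvature of a gradient expanding soliton, even under the assumption of positive scalar curvature.
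\end{remark}

\begin{remark}
The construction needs a Ricci-flat cone whose link has short circles and about which a smooth filling oscillates, together with one further direction for the edge. Our choice of link gives $n\geq7$, and we make no claim in dimensions four to six. We also do not know whether the cones of Theorem~\ref{main} arise from shrinking solitons.
\end{remark}

\end{document}
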